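\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\pr}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\Arc}{\mathcal{A}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\Green}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Prep}{Prep}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Supp}{Supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
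\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Invariant Sets for Random Iteration]{Rigidity of Invariant Sets for Random Iteration of Rational Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Furstenberg proved that a closed subset of the unit circle invariant under $z^2$ and $z^3$ is finite or is the whole circle. We prove a counterpart for non-commuting rational maps. Let $f$ be a Collet--Eckmann or semi-hyperbolic rational map, and let $g$ be any rational map of degree at least two whose set of preperiodic points differs from that of $f$. Then every infinite closed subset of the Julia set of $f$ which is forward invariant under $f$ and $g$ contains a real-analytic arc. For polynomials, such a set can exist only if both maps preserve a circle or a finite union of lines. If $f$ is a Latt\`es map whose multiplier has no real power, then every orbit of the semigroup is finite or dense.

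We apply this to random iteration with no regularity assumption on the noise, which may be a coin toss. We obtain conditions under which the random Julia set has dimension less than two and carries a unique equilibrium state for every H\"older potential, without a pressure gap.
\end{abstract}
\maketitle

\section{Overview}

All rational maps which we iterate have degree at least two. Let $\tau$ be a compactly supported probability measure on the space of such maps, and let $(T_j)_{j\in\Z}$ be independent maps with law $\tau$. Put $T_m^n = T_{n-1}\circ\cdots\circ T_m$, and let $G$ be the semigroup generated by $\Supp(\tau)$. A set $L\subseteq\Chat$ is \emph{invariant} if $w(L)\subseteq L$ for all $w\in G$.

The noise cannot move an orbit out of an invariant set, and much of the theory depends on knowing what the closed invariant sets are. Sumi \cite{Su11}, following Forn\ae ss and Sibony \cite{FS}, showed that if none of them lies in the Julia set of $G$, then the random Julia set almost surely has zero area and the averaged dynamics is equicontinuous. He also showed how to control these sets when the noise fills an open subset of a holomorphic family \cite{Su11,Su21}. When $\tau$ is supported on two maps this method is unavailable, and the question is one of rigidity. Its model is the following theorem.

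\begin{theorem}[Furstenberg \cite{Fu}]
A closed subset of the unit circle which is invariant under $z^2$ and $z^3$ is finite or is the whole circle.
\end{theorem}

Benoist and Quint \cite{BQ} proved analogous results for non-commutative semigroups acting on homogeneous spaces. For rational maps, Cabrera and Makienko \cite{CM} discuss the analogue of Furstenberg's problem on invariant measures, and Stankewitz \cite{St} treats sets which are invariant both forward and backward under two polynomials. The \emph{finite} forward invariant sets are controlled by arithmetic. Write $\Prep(f)$ for the set of preperiodic points of $f$.

\begin{theorem}[Baker and DeMarco {\cite[Theorem 1.2]{BD}}]\label{thmBD}
If $\Prep(f)\cap\Prep(g)$ is infinite, then $\Prep(f) = \Prep(g)$, and in particular $J(f) = J(g)$.
\end{theorem}

The subject of this paper is the infinite invariant sets. Call a semigroup \emph{non-elementary} if two of its elements have different sets of preperiodic points; it suffices that two of them have different Julia sets. Call a rational map \emph{non-uniformly hyperbolic} if it is Collet--Eckmann or semi-hyperbolic (see Section \ref{secdefs}). This class contains all hyperbolic and all postcritically finite maps.

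\begin{theorem}\label{thmarc}
Let $G$ be a non-elementary semigroup of rational maps containing a non-uniformly hyperbolic map $f$. Then every infinite closed invariant set $L\subseteq J(f)$ contains a real-analytic arc. Furthermore, if $L\neq\Chat$, then there are only finitely many points at which two $C^1$ arcs contained in $L$ cross transversally.
\end{theorem}

No expansion, genericity or Diophantine condition is imposed on the other elements of $G$, and $L$ may contain critical points. For polynomials we can identify the arcs.

\begin{theorem}\label{thmpoly}
Let $G$ be a non-elementary semigroup of polynomials containing a non-uniformly hyperbolic map $f$. Then either the set
\[
\{z\in J(f) : w(z)\in J(f)\text{ for all }w\in G\}
\]
is finite, or $G$ has an invariant circle or an invariant finite union of straight lines.
\end{theorem}

\begin{corollary}\label{corquad}
Suppose that $f(z) = z^2 + c$ is non-uniformly hyperbolic, that $c'\neq c$, and that $c$ and $c'$ are not both real. Then only finitely many points remain in $J(f)$ under all compositions of $z^2 + c$ and $z^2 + c'$.
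\end{corollary}

The real case is a true exception. If $c\in(-2,1/4)$ is such that $J(f)$ is a dendrite, and $c'$ is real and close to $c$, then there is an invariant interval in $J(f)$.

\begin{corollary}\label{corlattes}
Let $f$ be a Latt\`es map induced by a torus map $z\mapsto\alpha z + \beta$, where no positive power of $\alpha$ is real. Let $g$ be any rational map with $\Prep(g)\neq\Prep(f)$. Then all but finitely many points of $\Chat$ have dense orbits under $\langle f,g\rangle$, and the remaining points have finite orbits.
\end{corollary}
\begin{proof}
By Theorem \ref{thmBD}, finitely many points have finite orbits. Let $L$ be the closure of an infinite orbit. Its preimage in the torus is closed, is invariant under $\alpha z + \beta$, and contains a smooth arc by Theorem \ref{thmarc}. Since $\alpha/|\alpha|$ is not a root of unity, the images of this arc accumulate on straight lines of every direction. Some of these lines are dense, so $L = \Chat$.
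\end{proof}

We now return to random iteration. Simmons \cite{Si} extended the theorem of Denker and Urba\'nski \cite{DU} on the uniqueness of equilibrium states to random systems close to a single map or to a generic finite set of maps. These results require the potential to satisfy a pressure gap. Where Theorems \ref{thmarc} and \ref{thmpoly} rule out invariant sets, explicit conditions can replace genericity, and on the Julia set no gap is needed.

A \emph{trap} is a nonempty finite union $B$ of Jordan domains with disjoint closures such that $T(\overline B)\subseteq B$ for all $T\in\Supp(\tau)$. For polynomials, a small disk about $\infty$ is a trap. Let $\JJ_n$ denote the Julia set of the sequence $(T_j)_{j\geq n}$.

\begin{theorem}\label{thmrandom}
Let $B$ be a trap for $\tau$, and suppose that
\begin{enumerate}[A)]
\item $G$ is non-elementary and contains a non-uniformly hyperbolic map $f$, each of whose attracting cycles has a point which some element of $G$ sends into $B$;
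\item $J(f)$ has no nonempty finite invariant subset;
\item either $J(f)$ contains no real-analytic arc, or $G$ consists of polynomials and has no invariant circle and no invariant finite union of lines.
\end{enumerate}
Then
\begin{enumerate}[i)]
\item $\sup_{z\in\Chat}\pr(T_0^n(z)\notin B)$ tends to zero exponentially fast;
\item almost surely, the upper box dimension of $\JJ_0$ is less than two;
\item for every $\alpha\in(0,1]$, every random $\alpha$-H\"older potential $\phi$ with $\EE\|\phi\|_\alpha < \infty$ has exactly one equilibrium state on the Julia set.
\end{enumerate}
\end{theorem}

\begin{example}
Toss a coin to choose between $z^2 + c$ and $z^2 + c'$, where $z^2 + c$ is non-uniformly hyperbolic with no attracting cycle in $\C$, and $c\notin\R$; for instance $c = i$. Theorem \ref{thmrandom} applies for all but countably many $c'$. Indeed, (C) is checked in the proof of Corollary \ref{corquad}, and if (B) fails then $c' = y - x^2$ for two preperiodic points $x,y$ of $z^2 + c$.
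\end{example}

\begin{remark}
The idea of Theorem \ref{thmarc} is as follows. Arithmetic shows that orbits in $L$ grow exponentially. Hence many words nearly agree at a given point, and exchanging one for another translates a small piece of $L$ within $L$. We have no useful lower bound for the lengths of these translations. Instead, we count the scales at which they occur, and find many exchanges, made at different times, whose effects have the same size (Lemma \ref{lemchain}). Their sums fill out a segment.

Changing part of a word and following the displacement recalls the drift argument of \cite{BQ}. For self-similar sets, near coincidences are used to produce sumsets and arithmetic progressions in \cite{Ho} and \cite{FHOR}.
\end{remark}

\begin{remark}
We do not classify stationary measures, nor invariant sets which meet the Fatou set of $f$. For general rational maps, we do not prove that the arcs of Theorem \ref{thmarc} lie on finitely many curves.
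\end{remark}

\section{Fundamental definitions}\label{secdefs}

Notation is collected in Section \ref{secnotation}. In this section, distances and derivatives are spherical.

\begin{definition}
Let $f$ be a rational map without indifferent cycles. It is \emph{Collet--Eckmann} if there are $C > 0$ and $\lambda > 1$ such that $|(f^n)'(f(c))|\geq C\lambda^n$ for all $n$ and all critical points $c\in J(f)$. It is \emph{semi-hyperbolic} if no critical point in $J(f)$ is recurrent.
\end{definition}

Maps of either kind, and their iterates, satisfy the topological Collet--Eckmann condition; see \cite{PRS}. Thus the Fatou set is the union of the attracting basins, and there are $\rho_0 > 0$, $\xi < 1$ and $D < \infty$ with the following properties.
\begin{itemize}
\item[(F1)] For $y\in J(f)$, the components of $f^{-n}(B(y,\rho_0))$ have diameter $O(\xi^n)$, uniformly in $y$.
\item[(F2)] For each $x\in J(f)$ there are infinitely many $n$ such that $f^n$ has degree at most $D$ on the component of $f^{-n}(B(f^n(x),\rho_0))$ containing $x$.
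\end{itemize}

The proof of Theorem \ref{thmarc} uses only two properties of $f$: the cycles in $J(f)$ are repelling, and the following lemma holds. Both properties pass to iterates. For related estimates see \cite{LPS}.

\begin{lemma}\label{lemunbounded}
Let $f$ be non-uniformly hyperbolic, and suppose that the orbit of $x\in J(f)$ contains no critical point. Then $\sup_n|(f^n)'(x)| = \infty$.
\end{lemma}
\begin{proof}
Put $x_n = f^n(x)$. Suppose that for infinitely many $n$, a disk of fixed radius about $x_n$ pulls back univalently to $x$. Then the conclusion follows from (F1) and the Schwarz lemma. For semi-hyperbolic maps this is always the case, by a theorem of Urba\'nski \cite{Ur}. By (F1) it is also the case whenever $(x_n)_n$ accumulates on no critical point. So assume that $f$ is Collet--Eckmann and that $(x_n)_n$ does accumulate on a critical point.

For a critical point $c\in J(f)$, let $\wt B(c,\delta)$ be the component of $f^{-1}(B(f(c),\delta))$ containing $c$. By \cite[Theorem A]{Ri} (see also \cite[\S2.1]{RS}), $f$ is \emph{backward contracting}. This means that for each $r > 1$ and all small $\delta$, every component of $f^{-m}(\wt B(c,r\delta))$, $m\geq 0$, which is within distance $\delta$ of a critical value has diameter less than $\delta$.

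Fix a large $r$, and choose $n_1$ so that $x_{n_1}$ is very close to a critical point $c_1$. Given $n_k$ and $c_k$, put $\delta_k = \dist(x_{n_k + 1},f(c_k)) > 0$. Let $n_{k+1}$ be the first time after $n_k$ at which the orbit lies in some $\wt B(c_{k+1},\delta_k)$. Then $\delta_{k+1} < \delta_k$.

Pull $\wt B(c_{k+1},r\delta_k)$ back along the orbit to time $n_k + 1$. These pullbacks are small, so they miss the critical points in the Fatou set. If the pullback at a time $j\in(n_k,n_{k+1})$ contained a critical point $c$, its image would have diameter less than $\delta_k$. Then $x_j\in\wt B(c,\delta_k)$, contrary to the choice of $n_{k+1}$. So the pullback is univalent, and at time $n_k + 1$ its diameter is less than $\delta_k$.

Let $\ell_k$ be the local degree at $c_k$, and let $D_k = |(f^{n_k})'(x)|$. The Schwarz lemma gives
\[
\frac{D_{k+1}}{D_k}\geq \mathrm{const}\cdot\delta_k^{1 - 1/\ell_k}\,\frac{(r\delta_k)^{1/\ell_{k+1}}}{\delta_k}\geq 2\,\delta_k^{1/\ell_{k+1} - 1/\ell_k},
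\]
since the constant is independent of $r$. Let $\ell$ be the largest value which $\ell_k$ takes infinitely often, and put $e_k = 1/\ell_k - 1/\ell$. For large $k$ we have $e_k\geq 0$, and hence
\[
D_{k+1}\delta_{k+1}^{-e_{k+1}}\geq D_{k+1}\delta_k^{-e_{k+1}}\geq 2D_k\delta_k^{-e_k}.
\]
Thus $D_k\to\infty$ along the indices with $e_k = 0$.
\end{proof}

\section{Preliminaries from arithmetic dynamics}\label{secheights}

The following lemma contains all the arithmetic that we need. It follows from the arguments of \cite{BD} and \cite{BHPT}, and holds for arbitrary complex coefficients.

\begin{lemma}\label{lemheight}
Suppose that $\Prep(f)\neq\Prep(g)$. After $f$ and $g$ are replaced by suitable iterates, there are a function $h:\Chat\to[0,\infty]$, constants $H,A > 1$ and a finite set $Z$ with the following properties. Call a point $x$ \emph{high} if $h(x) > H$.
\begin{enumerate}[A)]
\item If $x$ is high, then $h(f(x))\geq\frac32h(x)$ and $h(g(x))\geq\frac32h(x)$.
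\item $Z$ contains the critical points of $f$ and $g$. No point of $Z$ and no periodic point of $f$ is high. If $x\notin Z$, then at least one of $f(x)$, $g(x)$ is high.
\item If two different words in $f$ and $g$ of length at most $n$ take the same value at $x$, then $h(x)\leq A^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first choose a field of definition $k\subseteq\C$ with a product formula, such that the canonical heights $\hat h_f$ and $\hat h_g$ on $\PP^1(\bar k)$ are different.

If the pair is conjugate to a pair defined over $\Qbar$, make this conjugacy and let $k$ be a number field. The zero sets of the two heights are then $\Prep(f)$ and $\Prep(g)$. Otherwise, conjugate so that one of the maps is defined over $\Qbar$ if this is possible, and let $k$ be the function field generated over $\Qbar$ by the coefficients. If neither map is conjugate to one over $\Qbar$, the zero sets are again $\Prep(f)$ and $\Prep(g)$, by Baker's theorem \cite{Ba}. If one map is defined over $\Qbar$, its height vanishes exactly on $\PP^1(\Qbar)$, a set which the other map does not preserve. In all cases $\hat h_f\neq\hat h_g$.

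If both heights tend to zero along a sequence of distinct points, then they are equal. This is a consequence of the equidistribution theorem for small points over product formula fields; see \cite[Chapter 10]{BR} and \cite[\S5]{BD}. Hence for some $\eta > 0$ the set
\[
Z_0 = \{x\in\PP^1(\bar k) : \hat h_f(x) < \eta\text{ and }\hat h_g(x) < \eta\}
\]
is finite.

Let $h$ be the logarithmic Weil height on $\PP^1(\bar k)$, and let $h = \infty$ elsewhere. On $\PP^1(\bar k)$ it differs from $\hat h_f$ and $\hat h_g$ by bounded functions. Choose $H$ so large that (A) holds and that no critical point, periodic point or point of $Z_0$ is high. These properties persist under passage to iterates, because images of high points are high.

If $j$ is large and $x\notin Z_0$, then $f^j(x)$ or $g^j(x)$ is high. By \cite[Theorem 1.3]{BHPT}, two maps with different sets of preperiodic points have iterates generating a free semigroup, so we may choose $j$ such that $f^j$ and $g^j$ do so. Replace $f,g$ by $f^j,g^j$, and let $Z$ be the union of $Z_0$ and their critical points. This gives (B).

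For (C), the usual estimates for heights of sums and products of polynomials show, by induction, that a word of length at most $n$ has a homogeneous lift whose coefficient vector has height $e^{O(n)}$. Two different words define different maps. So the points where they agree are the zeros of a nonzero binary form over $k$ of height $e^{O(n)}$. The height of a zero exceeds that of the form by at most a constant.
\end{proof}

\section{Lemmas leading up to the proof of Theorem \ref{thmarc}}\label{seclemmas}

In this section and the next, $G$, $f$ and $L$ are as in Theorem \ref{thmarc}. We may assume that $L\neq\Chat$, and after a conjugacy that $L\subseteq\C$. Distances and derivatives are now Euclidean. Choose $g\in G$ with $\Prep(g)\neq\Prep(f)$, apply Lemma \ref{lemheight}, and replace $Z$ by $Z\cap L$. Note that no word in $f$ and $g$ has a high critical point.

Our first aim is to find a compact part of $L$ within which we can move with uniform expansion, and with a choice at every step.

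\begin{lemma}\label{lemreturn}
There exists $\delta > 0$ such that for every high point $y\in L$,
\[
\sup\{|(f^n)'(y)| : \dist(f^n(y),Z) > \delta\} = \infty.
\]
\end{lemma}
\begin{proof}
Let $N = \#Z$, and let $U$ be the closed $\delta$-neighborhood of $Z$. If $\delta$ is small, an orbit segment of $f$ contained in $U$ shadows an orbit segment in $Z$. After $N$ steps it therefore shadows a cycle, which is repelling. From then on, the derivative along any part of the segment is bounded below by a constant $c > 0$. The orbit of $y$ cannot remain in $U$ forever, since it would then land on the cycle.

By Lemma \ref{lemunbounded} there are times $n$ at which $|(f^n)'(y)|$ is arbitrarily large. If the orbit is outside $U$ at some time in $[n - N,n]$, the derivative at that time is at least a constant multiple of $|(f^n)'(y)|$, as $f'$ is bounded on $L$. Otherwise, the derivative at the next exit from $U$ is at least $c|(f^n)'(y)|$.
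\end{proof}

Put $K = \{x\in L : \dist(x,Z)\geq\delta\}$. A word $w$ is \emph{admissible} at $x\in L$ if $|w'(x)| > 2$ and $\dist(w(x),Z) > \delta$. This is an open condition on $x$, and it implies $w(x)\in K$.

\begin{lemma}\label{lemmoves}
Every point of $L\setminus Z$ has an admissible word; in particular $K\neq\emptyset$. Moreover, there is a finite set of words $\WW$ such that every $x\in K$ has two admissible words $a,b\in\WW$ which differ in their second letter, and for which $a(x)$ or $b(x)$ is high.
\end{lemma}
\begin{proof}
Given $x\in L\setminus Z$, choose $u\in\{f,g\}$ with $u(x)$ high. Then $f\circ u$ and $g\circ u$ have nonzero derivatives at $x$ and send $x$ to high points. By Lemma \ref{lemreturn}, there are words
\[
a = f^m\circ f\circ u,\qquad b = f^{m'}\circ g\circ u
\]
which are admissible at $x$. They are admissible at all nearby $x'\in L$. For such points $u(x')\notin Z$, so one of $f(u(x'))$, $g(u(x'))$ is high, and hence so is one of $a(x')$, $b(x')$. The compactness of $K$ completes the proof.
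\end{proof}

\begin{definition}
A \emph{move} at $x\in K$ is a word in $\WW$ which is admissible at $x$. A \emph{path} from $x$ is a composition of finitely many moves, each made at the endpoint of the previous one.
\end{definition}

Let $M$ be an upper bound for $|w'|$ on $L$, for all $w\in\WW$. By compactness there is $\rho > 0$ such that for every move $w$ at a point $x$, the branch of $w^{-1}$ sending $w(x)$ to $x$ maps $B(w(x),\rho)$ univalently into $B(x,\rho)$. The same then holds for every path $p$. Put $r_0 = \rho/8$. By the Koebe theorems, the map $\zeta\mapsto p(x + \zeta/p'(x))$ is univalent for $|\zeta| < 2r_0$, and
\begin{equation}\label{koebe}
p\bigl(x + \zeta/p'(x)\bigr) = p(x) + \zeta + O(|\zeta|^2)\qquad(|\zeta|\leq r_0),
\end{equation}
uniformly in $x$ and $p$.

Next we show that a suitable path has near coincidences at many different scales.

\begin{lemma}\label{lemscales}
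Every set of $N\geq 1$ points of $\C$ contains distinct points $y,y_1,\ldots,y_q$ with $q\geq\ln N/\ln 400$ and $|y_{i+1} - y|\leq|y_i - y|/5$ for all $i < q$.
\end{lemma}
\begin{proof}
We use induction on $N$, the case $N = 1$ being trivial. Let $d > 0$ be the diameter of the set. It is covered by $400$ squares of diameter less than $d/10$. One of them contains at least $N/400$ of the points, and not all of them. Apply the inductive hypothesis there to obtain $y,y_2,\ldots,y_q$, and let $y_1$ be a point of the set with $|y_1 - y|\geq d/2$.
\end{proof}

\begin{lemma}\label{lemblock}
There exists $\kappa > 0$ with the following property. For each $\eps\in(0,1)$ there is $S(\eps) < \infty$ such that from every $x\in K$ there are nonempty paths $p,p_1,\ldots,p_q$ for which, writing $t_i = p_i(x) - p(x)$,
\begin{gather}
\label{block1} |p_i'(x)/p'(x) - 1| < \eps,\qquad e^{-S(\eps)} < |t_i| < \eps,\qquad |t_{i+1}| < |t_i|/4,\\
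\label{block2} \ln|p'(x)| < S(\eps),\qquad q > \kappa\ln|p'(x)|.
\end{gather}
\end{lemma}
It is essential that $\kappa$ does not depend on $\eps$. We will need no information about $S(\eps)$.
\begin{proof}
Fix $x\in K$ and a large $n$, and let $\ell$ bound the lengths of the words in $\WW$. One move takes $x$ to a high point. By Lemma \ref{lemheight}(A), a further $O(n)$ moves take it to a point $y$ with $h(y) > A^{\ell n}$. From $y$ make $n$ more moves, each time choosing one of the two given by Lemma \ref{lemmoves}. This produces $2^n$ different words of length at most $\ell n$. By Lemma \ref{lemheight}(C), their values at $y$ are distinct.

We thus have $2^n$ paths from $x$ with distinct endpoints. Each satisfies $0 < \ln|p'(x)|\leq Cn$, where $C$ is independent of $x$, $n$ and $\eps$. Sort them into $O(n\eps^{-4})$ classes so that within a class the endpoints differ by less than $\eps$ and the ratios of the derivatives are within $\eps$ of $1$. If $n$ is large, some class has at least $2^{n/2}$ members. Applying Lemma \ref{lemscales} to their endpoints gives $p,p_1,\ldots,p_q$ with $q\geq n\ln 2/(2\ln 400) > n/18$.

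With $\kappa = 1/(18C)$, these paths satisfy (\ref{block1}) and (\ref{block2}) for some finite $S$ depending on $x$. All conditions involved are open in $x$, so by compactness $S$ may be chosen independently of $x$.
\end{proof}

\begin{definition}
We call the data of Lemma \ref{lemblock} an \emph{$\eps$-block} from $x$ to $p(x)$, with \emph{main path} $p$ and \emph{alternatives} $p_i$. A \emph{chain} from $x_0\in K$ is a finite sequence of blocks, the first starting at $x_0$ and each later one starting where the previous one ends. Let $s_j$ be the logarithm of the modulus of the derivative at $x_0$ of the composition of the first $j$ main paths; thus $s_0 = 0$. The \emph{marks} of the $j$th block are the integers $\lfloor s_j - \ln|t_i|\rfloor$, $i = 1,\ldots,q$.
\end{definition}

A mark records the size of a displacement after it is transported back to $x_0$. The marks of one block are distinct, since $\ln 4 > 1$. If the $j$th block is an $\eps$-block, then $s_j - s_{j-1} < S(\eps)$, the block has more than $\kappa(s_j - s_{j-1})$ marks, and all of them lie in the interval
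\begin{equation}\label{markrange}
\bigl(s_j + \ln(1/\eps) - 1,\; s_j + S(\eps)\bigr).
\end{equation}

The next lemma is the heart of the proof. Blocks with a very small $\eps$ place their marks far ahead of $s_j$, which leaves time to mark the same integers again using blocks with a larger $\eps$.

\begin{lemma}\label{lemchain}
For all $x_0\in K$, $m\geq 1$ and $\eps > 0$, there is a chain from $x_0$, made of $\eps'$-blocks with various $\eps'\leq\eps$, in which $m$ different blocks have a mark in common.
\end{lemma}
\begin{proof}
Fix an integer $k\geq 2m/\kappa$. Put $R_0 = 1$. For $i = 1,\ldots,k$, let
\[
\eps_i = \min(\eps,e^{-R_{i-1} - 1}),\qquad S_i = S(\eps_i),
\]
and let $R_i\geq 6S_i$ be an integer multiple of $R_{i-1}$. We prove the following statement by downward induction on $i$.
\begin{quote}
There are a chain from $x_0$ and an integer $a$ such that $s_j\leq a$ for all $j$, and such that $[a,a + R_i)$ contains at least $(k - i)\kappa R_i/2$ marks, counted with multiplicity.
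\end{quote}
For $i = k$ take the empty chain and $a = 0$. The case $i = 0$ is the lemma.

Assume the statement for some $i\geq 1$. Extend the chain by $\eps_i$-blocks until $s_j > a + R_i$. Consider the new blocks for which $a\leq s_{j-1}$ and $s_j\leq a + R_i - S_i$. By (\ref{markrange}), all their marks lie in $[a,a + R_i)$. Their increments $s_j - s_{j-1}$ add up to at least $R_i - 3S_i\geq R_i/2$, so they contribute at least $\kappa R_i/2$ marks.

Now divide $[a,a + R_i)$ into intervals of length $R_{i-1}$. One of these, say $[a',a' + R_{i-1})$, contains at least $(k - i + 1)\kappa R_{i-1}/2$ marks. Delete from the end of the chain all blocks with $s_j > a'$. Since $a'\geq a$, these are all $\eps_i$-blocks. By (\ref{markrange}) their marks exceed
\[
a' + \ln(1/\eps_i) - 1\geq a' + R_{i-1}.
\]
So no mark in $[a',a' + R_{i-1})$ is lost, and the statement holds for $i - 1$.
\end{proof}

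\section{Proof of Theorem \ref{thmarc}}

Fix $x_0\in K$ and $m\geq 1$. Apply Lemma \ref{lemchain} with a small $\eps$, which will be chosen in terms of $m$. Let $\sigma$ be the common mark.

Cut the chain at the end of each of the $m$ distinguished blocks. We obtain points $y_0 = x_0,y_1,\ldots,y_m$ of $K$ and paths $p_r$ from $y_{r-1}$ to $y_r$. Let $\wt p_r$ be obtained from $p_r$ by replacing the main path of its last block with the alternative whose mark is $\sigma$. Put
\[
\Lambda_r = p_1'(y_0)\cdots p_r'(y_{r-1}),\qquad v_r = \frac{\wt p_r(y_{r-1}) - y_r}{\Lambda_r},
\]
and $\Lambda_0 = 1$. By (\ref{block1}) and the definition of a mark, for $r = 1,\ldots,m$,
\begin{equation}\label{vsizes}
e^{-\sigma - 1} < |v_r|\leq e^{-\sigma},\qquad |\Lambda_r|e^{-\sigma} < 3\eps,\qquad \left|\frac{\wt p_r{}'(y_{r-1})}{p_r'(y_{r-1})} - 1\right| < \eps.
\end{equation}
Suppose that $|\zeta|\leq 3me^{-\sigma}$ and that $\eps$ is small. Then (\ref{koebe}) and (\ref{vsizes}) give
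\begin{align*}
p_r(y_{r-1} + \Lambda_{r-1}\zeta) &= y_r + \Lambda_r\bigl(\zeta + O(m^2\eps e^{-\sigma})\bigr),\\
\wt p_r(y_{r-1} + \Lambda_{r-1}\zeta) &= y_r + \Lambda_r\bigl(\zeta + v_r + O(m^2\eps e^{-\sigma})\bigr).
\end{align*}
Choose $\eps$ so small that $18m\eps\leq r_0$ and that each of these errors is at most $e^{-\sigma}/m$.

Let $I\subseteq\{1,\ldots,m\}$, and suppose that $x_0 + z\in L$ with $|z|\leq me^{-\sigma}$. Starting from $x_0 + z$, apply $\wt p_r$ at step $r$ if $r\in I$, and $p_r$ otherwise. Since $L$ is invariant, there is $\theta$ with $|\theta|\leq e^{-\sigma}$ such that
\begin{equation}\label{cube}
y_m + \Lambda_m\Bigl(z + \sum_{r\in I}v_r + \theta\Bigr)\in L.
\end{equation}

We now enlarge this configuration to a definite size. Each move multiplies the derivative by a factor in $(2,M]$, so there is a path $p$ from $y_m$ such that $\beta := \Lambda_mp'(y_m)$ satisfies
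\[
r_0/M < 3me^{-\sigma}|\beta|\leq r_0.
\]
Let $\psi_m(\zeta) = p(y_m + \zeta/p'(y_m))$. This map is univalent on $B(0,2r_0)$, with $\psi_m(0)\in K$ and $\psi_m'(0) = 1$. By (\ref{cube}),
\begin{equation}\label{cubetwo}
\psi_m\Bigl(\beta z + \sum_{r\in I}\beta v_r + \beta\theta\Bigr)\in L.
\end{equation}
Here the argument of $\psi_m$ has modulus at most $r_0$, and each of $\beta v_r$ and $\beta\theta$ is $O(1/m)$.

Consider the convex set $Q_m = \{\sum_rc_r\beta v_r : 0\leq c_r\leq 1\}$. Any three vectors in the plane are linearly dependent, so each point of $Q_m$ has a representation in which all but at most two of the $c_r$ are $0$ or $1$. Thus the sums $\sum_{r\in I}\beta v_r$ are $O(1/m)$-dense in $Q_m$. Projecting onto the real and imaginary axes shows that the diameter of $Q_m$ is at least
\[
\frac12\sum_r|\beta v_r|\geq\frac{r_0}{6eM}.
\]

Let $m\to\infty$ along a subsequence such that $\psi_m$ converges to a univalent map $\psi$, and $Q_m$ converges to a compact convex set $Q$ in the Hausdorff metric. Then $Q$ is not a point. Taking $z = 0$ in (\ref{cubetwo}) gives $\psi(Q)\subseteq L$. So $L$ contains a real-analytic arc.

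Finally, suppose that two $C^1$ arcs in $L$ cross transversally at a point outside $Z$. Applying an admissible word, we may assume that this point lies in $K$, and take it as $x_0$. Let $x_0 + z$ range over the two arcs. Since $me^{-\sigma}\to 0$ if we choose $\eps = o(1/m)$, the resulting sets of points $\beta z$ converge, along a further subsequence, to two non-parallel segments $E_1,E_2$. By (\ref{cubetwo}), $\psi(Q + E_i)\subseteq L$ for $i = 1,2$. One of the sets $Q + E_i$ has an interior point. So $L$ is a closed $f$-invariant subset of $J(f)$ with an interior point, and $L = \Chat$ by Montel's theorem. This is contrary to our assumption. \qed

\section{Proof of Theorem \ref{thmpoly}}

In this section $f$ is a non-uniformly hyperbolic polynomial of degree $d$, $J = J(f)$, and $\Green$ is the Green function of $f$. For $\delta > 0$, let $\Arc_\delta$ be the set of univalent maps $\psi:\Delta\to\C$ with $|\psi'(0)|\geq\delta$ and $\psi((-1,1))\subseteq J$. It is compact by the Koebe theorems.

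We show first that arcs in $J$ can be enlarged to a definite size, and then that distinct arcs of a definite size cannot accumulate. Both lemmas apply also to the iterates of $f$.

\begin{lemma}\label{lemzoom}
There exists $\delta > 0$ such that for every $\psi\in\bigcup_{\eta > 0}\Arc_\eta$, there are $n\geq 1$ and a real affine map $A$ with $A(\Delta)\subseteq\frac1{10}\Delta$ and $f^n\circ\psi\circ A\in\Arc_\delta$.
\end{lemma}
\begin{proof}
Let $x = \psi(0)$, and let $n$ be a large time given by (F2). The corresponding component is simply connected by the maximum principle. Let $\varphi$ be its Riemann map, with $\varphi(0) = x$. Then $f^n\circ\varphi = f^n(x) + \rho_0b$, where $b$ is a Blaschke product of degree at most $D$ with $b(0) = 0$.

Put $a = |\varphi'(0)|/(8|\psi'(0)|)$, which is small by (F1). By the Koebe quarter theorem, $\chi(z) = \varphi^{-1}(\psi(az))$ is a univalent self-map of $\Delta$, with $\chi(0) = 0$ and $|\chi'(0)| = 1/8$. Hence
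\[
f^n(\psi(az)) = f^n(x) + \rho_0\,b(\chi(z))
\]
belongs to a compact family of nonconstant holomorphic functions on $\Delta$, and this family does not depend on $\psi$. For each member there is a disk with real center on which it and all nearby members are univalent, with derivative bounded below. A finite cover of the family gives $\delta$.
\end{proof}

\begin{lemma}\label{lemfinite}
If $\psi_k\to\psi$ in some $\Arc_\delta$, then $\psi^{-1}\circ\psi_k$ is real for all large $k$.
\end{lemma}
\begin{proof}
We first claim that for each $\eta > 0$ there is $t_\eta > 0$ such that every point with $0 < \Green < t_\eta$ can be joined to $\{\Green = t_\eta\}$ by a curve in $\{\Green > 0\}$ of diameter less than $\eta$. Choose $t$ so small that $E = \{t\leq\Green\leq dt\}$ lies within $\rho_0/2$ of $J$, with $t$ and $dt$ regular values. By the maximum principle, each point of $E$ can be joined in $E$ to $\{\Green = dt\}$, and by compactness the curve can be taken to have bounded length. By (F1), the lifts of these curves under $f^n$ have diameter $O(\xi^n)$. Concatenating lifts proves the claim, with $t_\eta = t/d^N$ for a large $N$.

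For large $k$, the curve $\psi^{-1}\circ\psi_k([-\frac34,\frac34])$ contains the graph of a real-analytic function $u_k$ on $[-\frac12,\frac12]$, and $u_k\to 0$. Suppose that infinitely many $u_k$ are nonzero. Then for any $\eps > 0$ we can find three distinct ones of modulus less than $\eps$, and a point of $(-\frac14,\frac14)$ at which their values are distinct.

Since $J$ is the boundary of $\{\Green > 0\}$, near the middle one of these three points there is a point $\zeta$, lying strictly between the other two graphs, with $\Green(\psi(\zeta)) > 0$. A curve in $\{\Green > 0\}$ starting at $\psi(\zeta)$ cannot cross the images of those graphs. If its diameter is less than a constant $\eta$ depending only on $\psi$, it therefore stays within $O(\eps)$ of $J$. For small $\eps$ this contradicts the claim.
\end{proof}

The Riemann surface in the next proof is a version of constructions of Eremenko \cite{Er} and Inou \cite{In}.

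\begin{proposition}\label{propstraight}
If $J$ is not a circle, then every real-analytic arc in $J$ is mapped into a straight line by some iterate of $f$.
\end{proposition}
\begin{proof}
\emph{Step 1: a periodic arc.} Let $\psi_0$ parametrize a piece of the arc. Repeated use of Lemma \ref{lemzoom} gives a sequence $\psi_{j+1} = f^{n_j}\circ\psi_j\circ A_j\in\Arc_\delta$. Take $i < j$ far along a convergent subsequence. By Lemma \ref{lemfinite}, the map $\vartheta = \psi_j^{-1}\circ\psi_i:\frac12\Delta\to\Delta$ is real. Writing $\psi_j = f^q\circ\psi_i\circ A$, we get
\[
f^q\circ\psi_i\circ(A\circ\vartheta) = \psi_i.
\]
The map $A\circ\vartheta:\frac12\Delta\to\frac1{10}\Delta$ is real and univalent. So it has a real attracting fixed point, and a real linearizing coordinate there. Hence $F = f^{2q}$ has a repelling fixed point with multiplier $\lambda > 1$, and an entire Poincar\'e function
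\[
\Phi(\lambda z) = F(\Phi(z)),\qquad\Phi'(0)\neq 0,
\]
which maps a real neighborhood of $0$ into $\psi_i((-1,1))$. In particular $\Phi(\R)\subseteq J$. By analytic continuation, it suffices to prove that $\Phi(\R)$ lies in a line.

\emph{Step 2: the arc overlaps itself.} Choose infinitely many disjoint intervals $I_k\subseteq(a,\lambda a)$, where $a > 0$ is small. Apply Lemma \ref{lemzoom} to $F$ and the arcs $\Phi(I_k)$. We obtain maps $\Phi\circ A_k'$ in a fixed $\Arc_{\delta'}$, where $A_k'$ is real affine and sends $(-1,1)$ into some $\lambda^{m_k}I_k$. These intervals are pairwise disjoint. So by Lemma \ref{lemfinite} there are distinct $z_1,z_2\in\R$ and a real biholomorphic germ $\vartheta$ with $\vartheta(z_1) = z_2$ and $\Phi\circ\vartheta = \Phi$. Since $\vartheta$ is real, also $\Phi^*\circ\vartheta = \Phi^*$.

\emph{Step 3: the arc is algebraic.} For $z\in\C$, let $\Theta(z)$ be the irreducible germ of an analytic curve in $\C^2$ which is the image of the germ $(\C,z)$ under $(\Phi,\Phi^*)$. With the charts given by normalization, the set $\Sigma$ of these germs is a Riemann surface. We have $(\Phi,\Phi^*) = (\pi_1,\pi_2)\circ\Theta$, where $\Theta:\C\to\Sigma$ is holomorphic and onto, and $\pi_1,\pi_2$ are nonconstant holomorphic functions. Thus $\Sigma$ is neither hyperbolic nor compact, and so it is $\C$ or $\C\setminus\{0\}$.

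The map $(F,F^*)$ induces a holomorphic map $P:\Sigma\to\Sigma$ with $\Theta(\lambda z) = P(\Theta(z))$. It is at most $(\deg F)^2$-to-one, hence rational. If $P$ were injective, then so would be $\Theta$, since $\Theta$ is injective near $0$ and $\Theta(z) = P^n(\Theta(z/\lambda^n))$. But $\Theta(z_1) = \Theta(z_2)$. So $P$ has degree at least two. After replacing $F$ by $F^2$, each puncture of $\Sigma$ is a totally ramified fixed point of $P$. Let $N = \deg P$.

Near a puncture, use a B\"ottcher coordinate $\zeta$ for $P$ in which the puncture is $\infty$. The continuous subharmonic function $u = \Green\circ\pi_1$ satisfies $u(\zeta^N) = (\deg F)u(\zeta)$. It is therefore invariant under rotation by all $N^n$th roots of unity, and so it is a convex function of $\ln|\zeta|$. By the same equation, it either vanishes identically or tends to infinity. Hence $\pi_1$ is bounded near the puncture or has a pole there. So $\pi_1$ is rational, and likewise $\pi_2$.

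\emph{Step 4: the arc is straight.} If $\Sigma = \C\setminus\{0\}$, then $F$ is a finite quotient of a power map. It is then conjugate to a power map or, up to sign, to a Chebyshev polynomial \cite{Mi}. As $J$ is not a circle, it is a segment, and we are done.

If $\Sigma = \C$, then $\pi_1$ and $\pi_2$ are polynomials, and $\deg F = N$. Complex conjugation of $z$ induces an antiholomorphic involution of $\Sigma$ which exchanges $\pi_1$ and $\overline{\pi_2}$. So $\pi_1$ and $\pi_2$ have the same degree $k$. The composition $b$ of $\pi_1$ with a B\"ottcher coordinate of $F$ satisfies $b(\zeta^N) = b(\zeta)^N$, so it is a constant multiple of $\zeta^k$. Thus near infinity $\pi_1$ is a function of $\zeta^k$, and so is $\pi_2$. Distinct points of $\Sigma$ are distinct germs, so $k = 1$. Therefore $\Phi^*$ is an affine function of $\Phi$, and $\Phi(\R)$ lies in a line.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmpoly}]
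The set in the statement is closed and invariant. Suppose that it is infinite. By Theorem \ref{thmarc} it contains a real-analytic arc. If $J$ is a circle, every element of $G$ maps an arc of $J$ into $J$, and so $J$ is invariant.

Otherwise, by Proposition \ref{propstraight}, the set contains a segment of a line $\ell$. For each $w\in G$ the image of this segment contains a real-analytic arc in $J$, so $f^n(w(\ell))$ lies in a line for some $n$. We claim that $w(\ell)$ lies in a line. After affine changes of coordinates, we may assume that $\ell = \R$, that $w$ is monic with $w(0) = 0$, and that $Q\circ w$ is real for some nonconstant polynomial $Q$. Comparing the $\deg w$ highest coefficients in $Q\circ w = Q^*\circ w^*$ gives $w = w^*$, which proves the claim.

Let $\mathcal E$ be the set of lines containing the sets $w(\ell)$, $w\in G$. Its union is invariant, and it remains to show that $\mathcal E$ is finite. Conjugate so that $f(z) = \sum a_jz^j$ is monic and centered. Suppose that $f$ maps one line of $\mathcal E$ into another, and let $R,R'$ be the reflections in these lines. Then $f\circ R = R'\circ f$. So $R$ fixes the barycenter of the critical points, which is $0$. Thus all lines of $\mathcal E$ pass through $0$. Writing $R(z) = \alpha\bar z$ and $R'(z) = \alpha'\bar z$, we get
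\begin{equation}\label{reflect}
a_j\alpha^j = \alpha'\,\overline{a_j}\qquad(0\leq j\leq d).
\end{equation}
In particular $\alpha' = \alpha^d$. Since $J$ is not a circle, $a_j\neq 0$ for some $j < d$. Then $\alpha^{d - j} = a_j/\overline{a_j}$, which leaves finitely many choices for $\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corquad}]
The two Julia sets differ, since a common Julia set would be invariant under translation by $c' - c$. So the semigroup is non-elementary. By the reflection argument above, an invariant circle is centered at $0$, and then $c = c' = 0$. Suppose that there is an invariant finite union of lines. They pass through $0$. If $c\neq 0$, then by (\ref{reflect}), $z^2 + c$ maps each of them into $c\R$. Hence it maps $c\R$ into itself, and $c$ is real. The same holds for $c'$. Now apply Theorem \ref{thmpoly}.
\end{proof}

\section{Proof of Theorem \ref{thmrandom}}

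\begin{proof}[Proof of \textup{(i)}]
The set $L = \{z : w(z)\notin B\text{ for all }w\in G\}$ is closed and invariant. If it met the Fatou set of $f$, it would contain an attracting cycle of $f$, contrary to (A). So $L\subseteq J(f)$. By (C) and Theorems \ref{thmarc} and \ref{thmpoly} it is finite, and by (B) it is empty. By compactness there are $N$ and $\eta > 0$ such that $\pr(T_0^N(z)\in B)\geq\eta$ for all $z$. Since orbits never leave $B$, independence gives
\begin{equation}\label{escape}
\pr(T_0^n(z)\notin B)\leq Ce^{-cn}
\end{equation}
for all $z$ and $n$, where $C,c > 0$ are constants.
\end{proof}

\begin{proof}[Proof of \textup{(ii)}]
Let $E = \{z : T_0^n(z)\notin B\text{ for all }n\geq 0\}$. The union $B'$ of the sets $T(\overline B)$, $T\in\Supp(\tau)$, is at a distance $c_0 > 0$ from $\Chat\setminus B$. Let $M > 1$ be a common Lipschitz constant for $\Supp(\tau)$. If $\dist(z,E) < c_0M^{-n-1}$, then $T_0^{n+1}(z)\notin B'$, and so $T_0^n(z)\notin B$.

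By (\ref{escape}), Fubini's theorem and the Borel--Cantelli lemma, almost surely the $c_0M^{-n-1}$-neighborhood of $E$ has area at most $e^{-cn/2}$ for all large $n$. So the upper box dimension of $E$ is at most $2 - c/(2\ln M)$.

Points outside $E$ are in the Fatou set by Montel's theorem. Each point of $E$ is a limit of points whose orbits enter $B'$, so equicontinuity fails there. Hence $E = \JJ_0$.
\end{proof}

\begin{proof}[Proof of \textup{(iii)}]
We show that (\ref{escape}) provides a random expanding metric. The rest is the standard cone argument; compare \cite{MSU}.

\emph{Step 1: expansion.} Let $P_n$ be the union of $\overline B$ and the critical values of all the maps $T_m^n$, $m < n$. The critical values of $T_j$ are independent of $(T_i)_{i > j}$. So by (\ref{escape}) and the Borel--Cantelli lemma, almost surely $P_n\setminus\overline B$ is finite and $P_n\cap\JJ_n = \emptyset$. Thus $W_n = \Chat\setminus P_n$ is a connected hyperbolic domain containing $\JJ_n$. Let $d_n$ be its hyperbolic distance. Since $W_n\subseteq\Chat\setminus\overline B$, the spherical distance is at most $C_1d_n$, where $C_1$ is a constant.

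The map $T_n:T_n^{-1}(W_{n+1})\to W_{n+1}$ is a covering. Its domain is a proper subset of $W_n$, because it misses a neighborhood of $\overline B$. So $T_n$ strictly expands the hyperbolic metrics. Fix $R$ such that the $d_0$-diameter of $\JJ_0$ is at most $R$ with positive probability. Let $\gamma_n < 1$ be the maximum of the hyperbolic derivatives of the inverse branches of $T_n$ on the closed $R$-neighborhood of $\JJ_{n+1}$, and put $\gamma_m^n = \gamma_m\cdots\gamma_{n-1}$. By the ergodic theorem these products decay exponentially, and almost surely
\[
K_n := \sum_{m < n}\|\phi_m\|_\alpha(C_1\gamma_m^n)^\alpha < \infty.
\]
Call the time $n$ \emph{good} if the $d_n$-diameter of $\JJ_n$ is at most $R$ and $K_n\leq K$. For a large constant $K$, good times almost surely occur infinitely often in both directions.

\emph{Step 2: convergence of the Perron--Frobenius operators.} Define $\LL_n:C(\JJ_n)\to C(\JJ_{n+1})$ by
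\[
\LL_n[u](y) = \sum_{T_n(x) = y}e^{\phi_n(x)}u(x),
\]
and put $\LL_m^n = \LL_{n-1}\cdots\LL_m$. There are no multiplicities, since $P_{n+1}\cap\JJ_{n+1} = \emptyset$. Let $\Cone_n(a)$ be the cone of positive functions $u$ on $\JJ_n$ such that $|\ln u(x) - \ln u(y)|\leq a\,d_n(x,y)^\alpha$ for all $x,y$.

Let $n$ be good and $m < n$. Given $x,y\in\JJ_n$, pair their preimages under $T_m^n$ by lifting a shortest geodesic from $x$ to $y$. At each time $j\in[m,n)$ the lifts have length at most $\gamma_j^nd_n(x,y)$. Hence
\[
\LL_m^n\,\Cone_m(a)\subseteq\Cone_n\bigl(K + a(\gamma_m^n)^\alpha\bigr).
\]
In particular $\LL_m^n$ maps $\Cone_m(3K)$ into $\Cone_n(2K)$ once $(\gamma_m^n)^\alpha\leq 1/3$. The diameter of $\Cone_n(2K)$ in the Hilbert metric of $\Cone_n(3K)$ is bounded in terms of $K$ and $R$. By Birkhoff's theorem \cite{Bi}, each such passage contracts the Hilbert metric by a fixed factor. This metric dominates the oscillation of $\ln(u/v)$, which no $\LL_n$ increases.

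Using the good times in the past, we find that $\LL_{-n}^0[1]/\max\LL_{-n}^0[1]$ converges uniformly to a positive continuous function $\rho_0$. We have $\rho_n\in\Cone_n(K)$ at good times, and $\LL_0[\rho_0] = \lambda_0\rho_1$, where $|\ln\lambda_0|\leq\|\phi_0\|_\infty + \ln\deg T_0$.

Using the good times in the future, we find that $\LL_0^n[u]/\LL_0^n[\rho_0]$ converges uniformly to a constant. This holds first for positive Lipschitz $u$, and then by linearity and density for all $u\in C(\JJ_0)$.

Let $\NN_0[u] = \LL_0[u\rho_0]/(\lambda_0\rho_1)$. This is the Perron--Frobenius operator of the potential
\[
\psi_0 = \phi_0 + \ln\rho_0 - \ln\rho_1\circ T_0 - \ln\lambda_0.
\]
We have $\NN_0[1] = 1$, so $\psi_0\leq 0$. Also $\NN_0^n[u]\to\int u\,d\mu_0$ uniformly, for a probability measure $\mu_0$ on $\JJ_0$. Consequently $(\mu_n)_n$ is the only sequence of probability measures on the sets $\JJ_n$ with $\NN_n^*\mu_{n+1} = \mu_n$.

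These measures define an invariant measure $\mu$ for the skew product. It is ergodic, because its normalized restriction to an invariant set of positive measure has marginal $\pr$ and satisfies the same equations.

\emph{Step 3: the variational inequality.} By ergodic decomposition it suffices to consider an ergodic measure $\sigma$ on the Julia set with marginal $\pr$. For systems with bounded degrees and derivatives, Simmons proves that the relative entropy $h_\sigma$ is the mean entropy of the conditional measures of $\sigma$ on the fibers $T_0^{-1}(y)$; see \cite[Proposition 8.2, Theorem 8.7 and the end of \S15]{Si}. So Jensen's inequality gives
\[
h_\sigma + \int\psi\,d\sigma\leq 0.
\]
Equality holds if and only if these conditional measures have the weights $e^{\psi_0}$, that is, if and only if $\sigma = \mu$. The coboundary $\ln\rho_0 - \ln\rho_1\circ T_0$ is bounded above by an integrable function, so its integral is zero. Therefore $h_\sigma + \int\phi\,d\sigma\leq\EE\ln\lambda_0$, with equality if and only if $\sigma = \mu$.
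\end{proof}

\section{Notational conventions}\label{secnotation}

$\Delta$ is the unit disk, and $B(x,r)$ is the open disk of radius $r$ about $x$. A \emph{real-analytic arc} is the image of a nondegenerate interval under a map univalent on a complex neighborhood of it. For a holomorphic function $\Phi$ we put $\Phi^*(z) = \overline{\Phi(\bar z)}$, and we call $\Phi$ \emph{real} if $\Phi^* = \Phi$.

A \emph{word} is a nonempty finite string in the letters $f,g$. We use the same symbol for the corresponding composition. Letters are counted in the order in which they are applied.

The space of rational maps has the topology of uniform convergence on $\Chat$, so degrees are bounded on compact sets. The base of the random system is $\Omega = \Supp(\tau)^\Z$, with the shift and the measure $\pr = \tau^\Z$. A subscript $n$ on a random object means that it is evaluated at the $n$th shift. The norm $\|\cdot\|_\alpha$ is the sum of the supremum norm and the H\"older seminorm. An \emph{equilibrium state on the Julia set} is a measure which maximizes $h_\sigma + \int\phi\,d\sigma$ among the invariant probability measures of the skew product on $\Omega\times\Chat$ which have marginal $\pr$ and are carried by $\{(\omega,z) : z\in\JJ_0(\omega)\}$. Here $h_\sigma$ is the entropy relative to the base.

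\end{document}
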